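# Strongly homogeneous Cantor sets in dimensions three and four

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Cantor set in $\mathbb R^n$ is *strongly homogeneous* if each of its self-homeomorphisms extends to $\mathbb R^n$. In 1979 Daverman constructed wild examples for $n\ge5$. We settle the two remaining dimensions. Every strongly homogeneous Cantor set in $\mathbb R^3$ is tame, which answers a question of Wright. In $\mathbb R^4$ there are infinitely many inequivalent wild ones.

## 1. Introduction

For a Cantor set $C\subset\mathbb R^n$, let $E(C)\le \operatorname{Homeo}(C)$ be the group of homeomorphisms that extend to homeomorphisms of $\mathbb R^n$. The set $C$ is *tame* if an ambient homeomorphism carries it into a line, and *wild* otherwise. For $n\geq2$, a tame Cantor set has $E(C)=\operatorname{Homeo}(C)$. We determine when this property characterizes tameness.

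**Previous results.** Garity, Repovš and Wright [GRW] constructed genus one Cantor sets in $\mathbb R^3$ with simply connected complement and trivial $E(C)$. Garity and Repovš realized all finitely generated abelian groups and all finitely generated free groups as $E(C)$ [GR1, GR2]. Wild Cantor sets on which $E(C)$ is transitive exist for all $n\ge3$; see [R].

Daverman [D] constructed wild Cantor sets with $E(C)=\operatorname{Homeo}(C)$ for all $n\ge5$. Wright [W] asked whether every strongly homogeneous Cantor set in $\mathbb R^3$ is tame. To my knowledge, both $n=3$ and $n=4$ have remained open.

**Theorem A.** *If $C\subset\mathbb R^3$ is a wild Cantor set, then $E(C)$ has index $2^{\aleph_0}$ in $\operatorname{Homeo}(C)$. In particular, a Cantor set in $\mathbb R^3$ is tame if and only if it is strongly homogeneous.*

Thus the complement of the tame Cantor set is the only open 3-manifold $S^3\setminus C$ in which every homeomorphism of the end space is realized.

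A group is *acyclic* if it has the integral homology of a point.

**Theorem B.** *Let $\Pi$ be a nontrivial finitely presented acyclic group. There is a Cantor set $C\subset\mathbb R^4$ with $\pi_1(\mathbb R^4\setminus C)\cong\Pi$ such that every homeomorphism of $C$ extends to a compactly supported homeomorphism of $\mathbb R^4$.*

These sets are wild, because their complements are not simply connected. Higman's group is finitely presented and acyclic [DV]. Its finite free powers give infinitely many inequivalent examples. All Cantor sets in $\mathbb R$ and $\mathbb R^2$ are tame, so together with [D] we obtain:

**Corollary.** *There is a wild strongly homogeneous Cantor set in $\mathbb R^n$ if and only if $n\ge4$.*

**Methods.** Theorem A uses cut-and-paste arguments for the Thurston norm [Th]. Studying a totally disconnected transformation group through separating surfaces is in the spirit of Pardon [P].

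For Theorem B we take a limit of finite configurations, as in projective Fraïssé theory [IS]. The use of acyclic spaces goes back to [D]. The main new step is an amalgamation theorem, Proposition 4.1. It rests on the fact that two 2-complexes in a 4-manifold generically meet in finitely many points.

Manifolds and submanifolds are PL. We freely use general position, regular neighbourhoods and handles [RS], and the standard theory of incompressible surfaces.

## 2. Dimension three

We use three published results.

* **Bing [B].** A Cantor set in $\mathbb R^3$ is tame if, for every $\varepsilon>0$, it is covered by the interiors of finitely many disjoint PL balls of diameter less than $\varepsilon$.
* **Moise [M, §36].** A homeomorphism between open subsets of $\mathbb R^3$ can be approximated, within any positive continuous error function, by a PL homeomorphism between the same sets.
* **Truss [Tr].** If a subgroup of $\operatorname{Homeo}(C)$ has index less than $2^{\aleph_0}$, there is a finite clopen partition of $C$ such that the subgroup contains all homeomorphisms preserving each part.

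Assume that $E(C)$ has index less than $2^{\aleph_0}$. We prove that $C$ is tame.

Take a compact manifold neighbourhood of $C$ whose components have diameter less than $\varepsilon$. Fill in the bounded complementary domains of each component, and keep the maximal resulting sets. These are disjoint connected manifolds with connected boundary, still of diameter less than $\varepsilon$. Fix one of them, $N$.

Call a compact subset of $\operatorname{int}N$ *engulfable* if it lies in the interior of a PL ball in $\operatorname{int}N$. By Moise's theorem this is equivalent to lying in an open 3-cell in $\operatorname{int}N$, so it is invariant under homeomorphisms of $N$. By pushing out a finger, the ball can be made to contain any one additional point of $\operatorname{int}N$ in its interior.

By Bing's theorem, it suffices to show that $C\cap N$ is engulfable.

### 2.1. Reduction to an irreducible manifold

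**Lemma 2.1.** *There is a clopen partition $C\cap N=A_1\sqcup\dots\sqcup A_m$ such that every homeomorphism of $C$ supported in one $A_i$ extends to a homeomorphism of $\mathbb R^3$ preserving $N$.*

*Proof.* Let $E_N\le E(C)$ consist of the maps that have an extension preserving $N$. By Moise's theorem, with error tending to zero at $C$, each $f\in E(C)$ has an extension $h_f$ that is PL off $C$. After a small adjustment away from $C$, the surface $h_f(\partial N)$ has rational vertices. So there are only countably many possibilities for $h_f(N)$.

If $h_f(N)=h_g(N)$, then $f^{-1}g\in E_N$. Hence $E_N$ has countable index in $E(C)$, and Truss's theorem applies to $E_N$. ∎

Suppose that $C\cap N$ is not engulfable. Let $Y$ be a minimal non-engulfable union of sets $A_i$, and put
$$W=N\setminus Y.$$

**Lemma 2.2.** *No sphere in $\operatorname{int}W$ encloses a point of $Y$. Hence $W$ is irreducible, and every torus in $\operatorname{int}W$ that encloses a point of $Y$ is $\pi_1$-injective in $W$.*

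*Proof.* We first show that every proper closed subset $Y'\subset Y$ is engulfable. Choose $A_i\subset Y$ not contained in $Y'$. By minimality, the interior of some ball contains $Y\setminus A_i$ and a point of $A_i$. It therefore contains a nonempty clopen subset of $A_i$. A homeomorphism of $A_i$ carries the proper closed subset $Y'\cap A_i$ into that clopen set. Its extension from Lemma 2.1 carries $Y'$ into the ball.

A sphere in $\operatorname{int}W$ bounds a ball $D\subset\operatorname{int}N$, since $\partial N$ is connected. Suppose $D$ meets $Y$. Then some open cell in $\operatorname{int}N$ contains $Y\setminus D$ and an interior point of $D$. Shrink $D$ into this cell by a homeomorphism supported near $D$ and fixing $Y\setminus D$. This shows that $Y$ is engulfable, a contradiction.

Finally, compressing a torus in $W$ produces a sphere that encloses the same points of $Y$. The loop theorem gives the last assertion. ∎

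Fix one of the sets $A_i\subset Y$ and call it $A$. Lemma 2.1 and Moise's theorem give:

> **(H)** Every homeomorphism of $A$ extends to a homeomorphism of $N$ that fixes $Y\setminus A$ pointwise and is PL on $\operatorname{int}W$.

### 2.2. An inequality for separating surfaces

For a compact orientable surface $F$, let $\chi_-(F)$ be the sum of $\max(0,-\chi)$ over its components. A *region* is a compact 3-manifold $U\subset\operatorname{int}N$, possibly disconnected, with $\partial U\cap Y=\emptyset$. For clopen $B\subset Y$ define
$$x(B)=\min\{\chi_-(\partial U): U\text{ a region},\ U\cap Y=B\}.$$

We use the following *surgery procedure*. Let $\Sigma\subset\operatorname{int}W$ be a closed surface with $\pi_1$-injective components. Let $F\subset W$ be a compact oriented surface transverse to $\Sigma$, with $\partial F\cap\Sigma=\emptyset$. Surger $F$ along innermost discs in $\Sigma$ until every intersection circle is essential in $\Sigma$. This preserves the homology class of $F$ and does not increase $\chi_-(F)$. If $F$ bounds a region, it preserves the intersection of that region with $Y$.

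The remaining circles are nontrivial in $\pi_1W$, so they bound discs on neither surface. Consequently **$\chi_-$ is additive under cutting and regluing along these circles.**

**Lemma 2.3.** *For disjoint clopen sets $B_1,\dots,B_n\subset Y$ there are disjoint regions $U_i$ with $U_i\cap Y=B_i$ and $\chi_-(\partial U_i)=x(B_i)$, all of whose boundary components are $\pi_1$-injective in $W$.*

*Proof.* Given disjoint minimizing regions, compress the union of their boundaries as far as possible. The regions stay disjoint and minimizing, and their boundary components become $\pi_1$-injective. So it suffices to arrange disjointness.

Inductively, choose $U_1,\dots,U_{n-1}$ as in the statement. Let $U$ be a minimizing region for $B_n$. Apply the surgery procedure to $\partial U$, with $\Sigma=\bigcup_{i<n}\partial U_i$. Now consider the closures of
$$U_i\setminus U\quad(i<n),\qquad U\setminus\bigcup_{i<n}U_i.$$
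After slight shrinking, these are disjoint regions for $B_1,\dots,B_n$. Their boundaries use each piece of $\Sigma$ and of $\partial U$ exactly once. Their total $\chi_-$ is therefore $\sum x(B_i)$, so each is minimizing. ∎

**Lemma 2.4.** *For disjoint clopen sets $B_1,\dots,B_n\subset Y$ and any clopen $D\subset Y$,*
$$\sum_{i=1}^n\bigl(x(B_i\cap D)+x(B_i\setminus D)-x(B_i)\bigr)\le 2x(D).$$

*Proof.* Take the $U_i$ from Lemma 2.3 and a minimizing region $U$ for $D$. Apply the surgery procedure to $\partial U$, with $\Sigma=\bigcup\partial U_i$. The regions $U_i\cap U$ and $\overline{U_i\setminus U}$ show that
$$x(B_i\cap D)+x(B_i\setminus D)\le x(B_i)+2\chi_-(\partial U\cap U_i).$$
Sum over $i$, using that the $U_i$ are disjoint. ∎

By (H), the function $x$ takes the same value $c$ on all nonempty proper clopen subsets of $A$. Partition $A$ into three nonempty clopen sets $B_i$. Choose a clopen $D\subset A$ that splits each of them nontrivially. Lemma 2.4 gives $3c\le2c$. Therefore
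$$x(B)=0\quad\text{for every proper clopen }B\subset A.\tag{1}$$

### 2.3. Excluding tori

By (1), some sphere or torus $T\subset\operatorname{int}W$ separates two points of $A$. By Lemma 2.2 it is an incompressible torus.

Let $R_+$ and $R_-$ be the closures of its two sides in $S^3$, and let $\varphi_\pm$ generate $H^1(R_\pm)\cong\mathbb Z$. Since $H_1(T)\cong H_1(R_+)\oplus H_1(R_-)$, each essential simple closed curve on $T$ is detected by $\varphi_+$ or by $\varphi_-$.

Choose properly embedded oriented surfaces $S_\pm\subset R_\pm\cap N$ that are dual to the restrictions of $\varphi_\pm$ and miss $Y$. They exist because a map to $S^1$ can be homotoped to be constant near the zero-dimensional set $Y$. Put
$$b=\max\{\chi_-(S_+),\chi_-(S_-)\},\qquad n=b+2.$$

Apply Lemma 2.3 to $n$ disjoint nonempty clopen subsets of $A$. From each region keep one component that meets $A$. By (1), its boundary consists of spheres and tori. Fill the spheres with the balls they bound in $W$. We obtain disjoint connected regions $U_1,\dots,U_n$, bounded by incompressible tori, each containing a nonempty clopen subset of $A$.

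By (H), we may move these regions simultaneously so that each contains points of $A$ on both sides of $T$. As $W$ is irreducible, a further isotopy makes every circle of $T\cap\bigcup\partial U_i$ essential on both surfaces.

Each $U_i$ meets $T$, and none contains $T$. So each $T\cap U_i$ is a nonempty union of annuli. All these annuli are parallel to one essential curve $\gamma\subset T$. Choose the sign for which $\varphi_\pm(\gamma)\ne0$, and write $R,\varphi,S$ for the corresponding objects.

Let $Z_i$ be a component of $U_i\cap R$ that contains a point of $A$. It meets $T$, because $U_i$ is connected and is not contained in $R$. Its boundary is assembled from annuli and tori, so it consists of tori. Choose a component $T_i$ of $\partial Z_i$ that meets $T$. Then $T_i$ contains an annulus of $T$, so $\varphi|_{T_i}\neq0$.

Let $V_i$ be the closed side of $T_i$ in $S^3$ that contains $Z_i$. The connected set $S^3\setminus R$ lies on the other side, so $V_i\subset R$. The tori $T_i$ are disjoint, so any two $V_i$ are disjoint or nested. They cannot be nested: $V_i\subset\operatorname{int}V_j\subset\operatorname{int}R$ contradicts $V_i\cap T\ne\emptyset$.

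At most one $V_i$ contains the connected set $S^3\setminus\operatorname{int}N$. Discard it, and shrink the others slightly. This leaves at least $b+1$ disjoint regions $V_i\subset\operatorname{int}(R\cap N)$. Each meets $Y$, so its boundary $T_i$ is $\pi_1$-injective in $W$.

Apply the surgery procedure to $S$, with $\Sigma=\bigcup T_i$. Since $\varphi|_{T_i}\ne0$, some component of $S\cap V_i$ has homologically nontrivial boundary in $T_i$. This component is not a disc. If it were an annulus, its two boundary curves would be parallel and coherently oriented on $T_i$. Together with an annulus in $T_i$ it would then form an embedded Klein bottle in $S^3$, which is impossible.

Thus $\chi_-(S\cap V_i)\ge1$ for each $i$, and
$$b\ge\chi_-(S)\ge b+1.$$
This contradiction shows that $C\cap N$ is engulfable. Theorem A follows, since $\operatorname{Homeo}(C)$ has cardinality $2^{\aleph_0}$. ∎

## 3. Configurations in dimension four

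Fix $\Pi$ as in Theorem B and a CW complex $X=K(\Pi,1)$. Then $\Pi$ is perfect. Moreover, the join $X*\Lambda$ is contractible for every nonempty discrete set $\Lambda$, since it is simply connected and acyclic.

A *bundle* means a principal $\Pi$-bundle, with $\Pi$ discrete. A bundle extends over a 1-handle with any prescribed holonomy. It extends over a 2-handle exactly when the attaching circle has trivial holonomy.

### 3.1. Definitions

A *box* is a compact connected 4-manifold $N\subset\mathbb R^4$ with connected boundary, together with a bundle on $\partial N$. Write $\Gamma=\pi_1N$.

A *configuration* $\mathcal A$ in $N$ consists of

* a nonempty compact 4-manifold $Z\subset\operatorname{int}N$, and
* a bundle on the *exterior* $P=N\setminus\operatorname{int}Z$ that extends the bundle on $\partial N$.

It is a *pattern* if $P$ is connected. Equivalently, each component $Z_i$ of $Z$ has connected boundary. The $Z_i$ are then boxes themselves. A pattern is *null* if all the maps $\pi_1Z_i\to\Gamma$ are trivial.

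An *isomorphism* of configurations is a PL homeomorphism of $N$ carrying one submanifold to the other, together with a bundle isomorphism covering it on the exteriors. Both must be the identity over $\partial N$. Adding or removing a collar of $\partial Z$ does not change the isomorphism class, and we suppress such collars.

There are two basic operations.

**Adding arcs.** Let $\alpha$ be a finite system of disjoint proper arcs in $P$ with ends on $\partial Z$. We form $\mathcal A+\alpha$ by attaching 1-handles to $Z$ along $\alpha$ and restricting the bundle.

**Drilling.** A configuration $\mathcal A^*$, with submanifold $Z^*\subset\operatorname{int}Z$, is a *drilling* of $\mathcal A$ if its bundle extends that of $\mathcal A$ and $Z$ is obtained from $Z^*$ by attaching handles of index at least 2. Dually, $Z\setminus\operatorname{int}Z^*$ is a regular neighbourhood in $Z$ of $\partial Z\cup K$, for a compact polyhedron $K$ of dimension at most 2.

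Drillings compose, and they induce bijections on the components of $Z$. Any configuration can be made a pattern by drilling out arcs that join its boundary components.

The two operations commute in the following sense. If $\mathcal A^*$ is a drilling of $\mathcal A$, the ends of $\alpha$ can be slid off the handles of index at least 2. This prolongs $\alpha$ to arcs ending on $Z^*$, and then
$$\mathcal A^*+\alpha\ \text{ is a drilling of }\ \mathcal A+\alpha.\tag{2}$$

**Lemma 3.1.** *Any two drillings of $\mathcal A$ have a common drilling, after they are moved by isomorphisms that are the identity on $P$ and its bundle. The common drilling may be taken to be a pattern.*

*Proof.* Let the drillings remove regular neighbourhoods of $\partial Z\cup K_0$ and $\partial Z\cup K_1$. By general position relative to $\partial Z$, we may assume that $(K_0\cap K_1)\setminus\partial Z$ is finite.

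The two bundles agree on $\partial Z$. Choose arbitrary equivariant identifications of their fibres at the finitely many other common points. This gives a bundle on $\partial Z\cup K_0\cup K_1$, and hence on its regular neighbourhood. Drill out this neighbourhood.

For each $i$, it is obtained from a regular neighbourhood of $\partial Z\cup K_i$ by adding handles of index at most 2. Uniqueness of regular neighbourhoods gives the first assertion. Drilling further arcs gives the second. ∎

For patterns with numbered boxes, write $\mathcal A\sim\mathcal B$ if they have drillings that are isomorphic by a map preserving the numbering. These drillings may be taken to be patterns. By Lemma 3.1, **$\sim$ is an equivalence relation.**

### 3.2. Tight patterns

For a pattern $\mathcal A$, choose a classifying map $f:P\to X$ and form
$$M(\mathcal A)=\operatorname{graph}(f)\cup(Z\times X)\subset N\times X,\qquad G(\mathcal A)=\pi_1M(\mathcal A).$$
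By van Kampen's theorem, $G(\mathcal A)$ is obtained by gluing the groups $\pi_1Z_i\times\Pi$ to $\pi_1P$ along the groups $\pi_1\partial Z_i$. In particular it is finitely generated. Inclusion induces a map
$$\theta:G(\mathcal A)\to\Gamma\times\Pi.$$

A path from the base point to a fibre $\{z\}\times X$, with $z\in Z$, determines a *fibre subgroup* of $G(\mathcal A)$. The map $\theta$ takes it isomorphically onto $1\times\Pi$. Killing all fibre subgroups gives $\Gamma$. Thus $\theta$ is onto, and $\theta^{-1}(1\times\Pi)$ is generated by the fibre subgroups.

Call $\mathcal A$ *tight* if $\theta$ is an isomorphism. A *refinement* of a pattern is obtained by replacing each of its boxes by a tight pattern in that box.

**Lemma 3.2.** *Let $\mathcal A$ be a pattern.*

1. *If $\mathcal B$ refines $\mathcal A$, then $G(\mathcal B)\to G(\mathcal A)$ is an isomorphism. Hence refinement preserves tightness and is transitive.*
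2. *A drilling of $\mathcal A$ that is a pattern is a refinement of $\mathcal A$.*
3. *For an arc $\alpha$, the map $G(\mathcal A)\to G(\mathcal A+\alpha)$ is onto. It identifies the fibre subgroups at the two ends of $\alpha$, compared along $\alpha$. In particular, adding arcs preserves tightness.*

*Proof.* Part 1 follows from van Kampen's theorem.

For part 2, consider one box $Z_i$ and its drilled version $Z_i^*$. The group of this one-box pattern in $Z_i$ is the quotient of $\pi_1Z_i^*\times\Pi$ by the attaching circles of the 2-handles. These circles have trivial holonomy. So the quotient is $\pi_1Z_i\times\Pi$.

For part 3, let $h$ be the 1-handle. Then $M(\mathcal A+\alpha)=M(\mathcal A)\cup(h\times X)$. The intersection of the two pieces is homotopy equivalent to two copies of $X$ joined by an arc. Apply van Kampen's theorem. ∎

Call a pattern *prepared* if each box $Z_i$ has a handle decomposition with indices at most 2, and each map
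$$\pi_1\partial Z_i\to\pi_1Z_i\times\Pi$$
is onto. In that case $\pi_1P\to G(\mathcal A)$ is onto.

**Every configuration has a prepared drilling.** To see this, first drill arcs to make the boundary of each component connected. Next take handle decompositions without 4-handles and drill the cocores of the 3-handles. Finally, for each element $(\gamma,a)$ of a finite generating set of $\pi_1Z_i\times\Pi$, drill an arc representing $\gamma$ and give it holonomy $a$. Drilling arcs does not change $\pi_1Z_i$. If needed, drill the cocores of 3-handles once more; this preserves surjectivity.

**Lemma 3.3.** *Let $\mathcal A$ be prepared. There are finitely many loops $\kappa_s$ in $P$, based at points of $\partial Z$ and trivial in $\Gamma\times\Pi$, such that $\ker\theta$ is normally generated by the sets of commutators $[\kappa_s,F_s]$. Here $F_s$ is the fibre subgroup at the base point of $\kappa_s$.*

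*If the loops are perturbed to a system $\alpha$ of disjoint arcs, then $\mathcal A+\alpha$ is tight.*

*Proof.* Put $K=\ker\theta$ and $H=\theta^{-1}(1\times\Pi)$. The group $H$ is generated by perfect subgroups, so it is perfect. Any fibre subgroup splits the map $H\to\Pi$, so
$$H/[K,H]\cong (K/[K,H])\times\Pi.$$
The first factor is both abelian and perfect. Hence $K=[K,H]$.

It follows that $K$ is normally generated by commutators $[\kappa,a]$, with $\kappa\in K$ and $a$ in a fibre subgroup. Finitely many suffice, because $G(\mathcal A)$ is finitely generated and $\Gamma\times\Pi$ is finitely presented. Since $\mathcal A$ is prepared, each $\kappa$ can be represented in $P$ after a change of base point.

In $G(\mathcal A+\alpha)$, the element $\kappa_s$ normalizes $F_s$ by Lemma 3.2(3). Thus $[\kappa_s,F_s]\subset F_s\cap\ker\theta=1$ in that group. The surjection $G(\mathcal A)\to G(\mathcal A+\alpha)$ therefore kills $K$. ∎

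**Lemma 3.4.** *Every tight pattern has a drilling, itself a pattern, for which $\pi_1P^*\to\Gamma\times\Pi$ is an isomorphism and each map $\pi_1\partial Z_i^*\to\Pi$ is onto.*

*Proof.* We may assume that the pattern is prepared. The kernel of $\pi_1\partial Z_i\to\pi_1Z_i\times\Pi$ has finitely many normal generators.

Turning the handle decomposition of $Z_i$ upside down shows that each of these is a product of conjugates of belt circles of 2-handles and their inverses. Band sums of parallel copies of the cocores therefore give disjoint proper discs in $Z_i$ whose boundaries represent the normal generators. The boundaries have trivial holonomy, so we may drill out these discs.

The new exterior has fundamental group $\pi_1P$ modulo these kernels. This quotient is $G(\mathcal A)=\Gamma\times\Pi$. Loops generating $\pi_1\partial Z_i$ can be chosen to miss the boundaries of the discs. So the boundary holonomy remains surjective. ∎

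**Lemma 3.5.** *Let $\mathcal A$ be tight. Let $\alpha$ be an arc with both ends on one box $Z_i$, and suppose that $\pi_1(Z_i\cup\alpha)\to\Gamma$ is trivial. Then $\mathcal A+\alpha\sim\mathcal A$.*

*Proof.* By (2), we may replace $\mathcal A$ by the drilling in Lemma 3.4. Join the ends of $\alpha$ by an arc $\beta\subset\partial Z_i$, chosen so that $\alpha\cup\beta$ has trivial holonomy. This loop is also trivial in $\Gamma$, so it is null-homotopic in $P$.

In a 4-manifold, proper arcs that are homotopic relative to their ends are isotopic. Hence $\alpha$ is boundary-parallel, and its 1-handle has a cancelling 2-handle in $P$. Attaching both handles gives a pattern isomorphic to $\mathcal A$. The pattern $\mathcal A+\alpha$ is a drilling of it. ∎

### 3.3. Small boxes

The first step in the next proof is a version of Dranishnikov's extension argument [Dr].

**Lemma 3.6.** *Let $N$ be a box and $\varepsilon>0$. For every sufficiently large $k$, there is a tight null pattern in $N$ with exactly $k$ boxes, each of diameter less than $\varepsilon$.*

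*Proof.* Sufficiently small boxes are automatically null.

Take a fine triangulation of $N$ with vertex set $V$. Extend the classifying map $\partial N\to X$, skeleton by skeleton, to a map $F:N\to X*V$. Require each simplex $\sigma$ to map into the contractible space $X*\operatorname{Vert}(\sigma)$.

The sets $F^{-1}(v)$, for $v\in V$, are disjoint compact subsets of $\operatorname{int}N$. Each lies in the star of $v$. Since $(X*V)\setminus V$ retracts to $X$, the bundle extends over the complement of their union. Small manifold neighbourhoods of these sets therefore give a configuration with small components. Add a small ball if it would otherwise be empty.

Let $\mathcal A$ be a prepared drilling of this configuration, and take loops $\kappa_s$ and arcs $\alpha_s$ from Lemma 3.3. Include a trivial loop if the list is empty. The arcs may be long, so we replace them by chains.

A 4-ball with trivial boundary bundle contains a tight pattern with exactly two boxes. Indeed, start with two disjoint balls, prepare them, and apply Lemma 3.3. Insert copies of this pattern into tiny disjoint balls spaced closely along each $\alpha_s$.

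Along the short intervening segments of $\alpha_s$, join the second box in each ball to the first box in the next ball by a 1-handle. Join the first and last boxes of the chain to the old box in the same way. All boxes of the resulting pattern $\mathcal B$ are small.

Inserting each two-box pattern adds a free factor $\Pi$ to $G(\mathcal A)$. By tightness, this factor is the fibre subgroup of both of its boxes. By Lemma 3.2(3), the handles along $\alpha_s$ identify all these factors with $F_s$, and they identify $F_s$ with its conjugate by $\kappa_s$.

Hence $G(\mathcal A)\to G(\mathcal B)$ is onto. As in Lemma 3.3, it kills each $[\kappa_s,F_s]$. So $\mathcal B$ is tight. Each extra ball in a chain increases the number of boxes by one. ∎

## 4. Amalgamation

**Proposition 4.1.** *Any two tight null patterns in a box $N$, each with boxes numbered $1,\dots,k$, are equivalent under $\sim$.*

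*Proof.* Let $\widetilde N$ be the universal cover of $N$, and let $\Lambda$ be the free $\Gamma$-set $\Gamma\times\{1,\dots,k\}$. A *labelling* of a configuration is a locally constant equivariant surjection $\widetilde Z\to\Lambda$, where $\widetilde Z$ is the preimage of $Z$. Drillings inherit labellings.

Call a labelled tight pattern *terminal* if it has exactly $k$ boxes. The labelling numbers these boxes. They are null, because $\Gamma$ acts freely on $\Lambda$. Conversely, choosing a lift of each box makes the two given patterns terminal. Lemma 3.5 gives:

> **(T)** Adding to a terminal pattern arcs over which its labelling extends produces an equivalent terminal pattern.

A *completion* of a labelled configuration $\mathcal A$ is a terminal pattern $\mathcal A^*+\alpha$, where $\mathcal A^*$ is a drilling of $\mathcal A$ and the labelling extends that of $\mathcal A^*$. A terminal pattern is its own completion.

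**Step 1: completions exist.** Take a prepared drilling and add the arcs of Lemma 3.3. Their loops are trivial in $\Gamma$, so the labelling extends over them.

The fundamental group of the exterior maps onto $\Gamma$, so the preimage of the exterior in $\widetilde N$ is connected. We can therefore join lifts with the same label by paths in this preimage. Project suitable paths and perturb them to disjoint arcs. Adding these arcs reduces the number of boxes to $k$ and preserves tightness. Note that the exterior of this completion still has connected preimage.

**Step 2: any two completions of $\mathcal A$ are equivalent.** Let them be $\mathcal A_0+\alpha_0$ and $\mathcal A_1+\alpha_1$. By Lemma 3.1, we may assume that $\mathcal A_0$ and $\mathcal A_1$ have a common drilling $\mathcal A_2$ that is a pattern. Prolong both systems of arcs to $\mathcal A_2$, and make them disjoint by general position. By (2), Lemma 3.2 and (T),
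$$\mathcal A_0+\alpha_0\ \sim\ \mathcal A_2+\alpha_0\ \sim\ \mathcal A_2+\alpha_0+\alpha_1\ \sim\ \mathcal A_2+\alpha_1\ \sim\ \mathcal A_1+\alpha_1.$$
Write $[\mathcal A]$ for the equivalence class of the completions of $\mathcal A$.

**Step 3: enlarging a configuration preserves this class.** Write $\mathcal A\subset\mathcal A'$ if $Z\subset\operatorname{int}Z'$, the bundle of $\mathcal A'$ is the restriction of that of $\mathcal A$, and the labellings agree. We claim that then $[\mathcal A]=[\mathcal A']$.

Decomposing $Z'\setminus\operatorname{int}Z$ into handles reduces the claim to the attachment of one handle. Let $\mathcal A^*+\alpha$ be the completion of $\mathcal A$ from Step 1.

* Suppose the handle has index at least 2. Then $\mathcal A$ is a drilling of $\mathcal A'$, so $\mathcal A^*+\alpha$ is also a completion of $\mathcal A'$.
* Suppose it is a 1-handle with core $\beta$. Prolong $\beta$ to $\mathcal A^*$ and make $\alpha$ disjoint from it. By (2), $\mathcal A^*+\beta+\alpha$ is a completion of $\mathcal A'$. By (T), it is equivalent to $\mathcal A^*+\alpha$.
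* Suppose it is a 0-handle. Make $\alpha$ miss this ball. Join the ball to a box of $\mathcal A^*+\alpha$ by an arc over which the labelling extends, as in Step 1. The result is a completion of $\mathcal A'$. The new 0-handle and 1-handle cancel, so it is isomorphic to $\mathcal A^*+\alpha$.

**Step 4: connecting the two patterns.** Let $\mathcal A_0,\mathcal A_1$ now be the two given terminal patterns. Put $J=X*\Lambda$, with $\Gamma$ acting trivially on $X$.

Each $\mathcal A_i$ determines an equivariant map $F_i:\widetilde N\to J$. Over its exterior, use a classifying map into $X$. Extend this over the lifted box with label $\lambda$ by a map into the cone $X*\{\lambda\}$. Choose the classifying maps, and their identifications with the given bundle, to agree on a collar of $\partial N$.

The space $J$ is contractible and $\Gamma$ acts freely on $\widetilde N$. Hence there is an equivariant homotopy $F:\widetilde N\times I\to J$ from $F_0$ to $F_1$, constant over that collar. Put
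$$S=F^{-1}(\Lambda)/\Gamma,\qquad O=F^{-1}(J\setminus X)/\Gamma.$$
Then $S$ is compact, and $O$ is an open neighbourhood of $S$ that misses the collar. The retraction $J\setminus\Lambda\to X$ gives a bundle on $(N\times I)\setminus S$. The open cones of $J\setminus X$ assign labels to the preimage of $O$.

Fix $k$ disjoint balls in the collar, labelled so as to use all of $\Lambda$. Write $S_t$ and $O_t$ for the slices at time $t$. A compact manifold neighbourhood $Z$ of $S_t$ in $O_t$, together with these balls, defines a labelled configuration $\mathcal C(Z,t)$.

The class $[\mathcal C(Z,t)]$ is independent of $Z$ by Step 3, since any two choices contain a third. It is also locally constant in $t$. Indeed, by compactness the same $Z$ works for all nearby $t$. The labels do not change, and a bundle over a product with an interval is a product bundle. So the class is constant on $I$.

For $i=0,1$, both $\mathcal C(Z,i)$ and $\mathcal A_i$ are contained in $\mathcal A_i$ with the $k$ balls added. Step 3 now gives $[\mathcal A_0]=[\mathcal A_1]$, that is, $\mathcal A_0\sim\mathcal A_1$. ∎

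An isomorphism between refinements of $\mathcal A$ is *over $\mathcal A$* if it is the identity on the exterior of $\mathcal A$ and on its bundle.

**Corollary 4.2.** *Let $\mathcal B$ and $\mathcal B'$ refine $\mathcal A$. Suppose their boxes are coloured so that each colour occurs in both patterns, and all boxes of any one colour lie in a single box of $\mathcal A$. Then $\mathcal B$ and $\mathcal B'$ have refinements that are isomorphic over $\mathcal A$ by a map preserving the inherited colours.*

*Proof.* By Lemma 3.6, refine both patterns so that they are null in each box of $\mathcal A$ and have the same number of boxes of each colour. Number the boxes compatibly with the colours. Apply Proposition 4.1 in each box of $\mathcal A$. The resulting drillings are refinements by Lemma 3.2(2). ∎

## 5. Proof of Theorem B

Work in a 4-ball $N$ with trivial boundary bundle. Let $\mathcal S_0$ be the tight pattern given by a smaller ball and the trivial bundle. The *mesh* of a pattern is the largest diameter of its boxes.

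### 5.1. Construction of the Cantor set

We construct successive refinements $\mathcal S_0,\mathcal S_1,\dots$, with mesh tending to zero, that have the following property.

> **(G)** For every $n$ and every refinement $\mathcal B$ of $\mathcal S_n$, some $\mathcal S_m$ refines a pattern isomorphic to $\mathcal B$ over $\mathcal S_n$.

A pattern has only countably many refinements up to isomorphism over it. Indeed, their boxes can be moved to have rational vertices, and a finite complex carries only countably many bundles relative to a subcomplex. We can therefore schedule the requirements $(n,\mathcal B)$ so that each is treated at some stage $m\ge n$.

To treat a requirement, apply Corollary 4.2 to $\mathcal B$ and any refinement of $\mathcal S_m$. Use the boxes of $\mathcal S_n$ as colours. We obtain a refinement of $\mathcal S_m$ that also refines a copy of $\mathcal B$ over $\mathcal S_n$. By Lemma 3.6, refine it further to have mesh less than $1/(m+1)$, with at least two boxes in each box of $\mathcal S_m$. Call the result $\mathcal S_{m+1}$.

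Let $C$ be the intersection, over all $m$, of the union of the boxes of $\mathcal S_m$. It is a Cantor set. The bundles on the exteriors combine to give a bundle on $N\setminus C$.

Call a pattern *good* if some $\mathcal S_m$ refines it. Its boxes then partition $C$ into nonempty clopen sets, and its bundle is the restriction of the bundle on $N\setminus C$.

By Lemma 3.4 and (G), the exterior of each $\mathcal S_n$ lies in the exterior $P^*$ of a good pattern whose holonomy $\pi_1P^*\to\Pi$ is an isomorphism. These exteriors exhaust $N\setminus C$. Hence
$$\pi_1(\mathbb R^4\setminus C)\cong\pi_1(N\setminus C)\cong\Pi.$$

### 5.2. Realizing arbitrary partitions

**Lemma 5.1.** *Let $\mathcal A$ be good, and let $\mathcal B$ be a refinement of $\mathcal A$ with boxes $B_1,\dots,B_k$. Let $C=C_1\sqcup\dots\sqcup C_k$ be a partition into nonempty clopen sets, with $C_j$ and $B_j$ in the same box of $\mathcal A$ for each $j$. Then there is an isomorphism $g$ over $\mathcal A$ such that $g\mathcal B$ is good and $g(B_j)\cap C=C_j$ for all $j$.*

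*Proof.* Choose $m$ so large that $\mathcal S_m$ refines $\mathcal A$ and each of its boxes meets only one $C_j$. Give such a box colour $j$, and give $B_j$ colour $j$.

Corollary 4.2 provides refinements $\mathcal B'$ of $\mathcal B$ and $\mathcal S'$ of $\mathcal S_m$, and a colour-preserving isomorphism $g_1:\mathcal B'\to\mathcal S'$ over $\mathcal A$. By (G), an isomorphism $g_2$ over $\mathcal S_m$ carries $\mathcal S'$ to a good pattern. Put $g=g_2g_1$.

The good pattern $g_2\mathcal S'$ refines $g\mathcal B$, so $g\mathcal B$ is good. The map $g_2$ preserves each box of $\mathcal S_m$. So the union of the boxes of $g_2\mathcal S'$ of colour $j$ meets $C$ exactly in $C_j$. These are precisely the boxes that lie in $g(B_j)$. ∎

### 5.3. Extending a homeomorphism

Let $f\in\operatorname{Homeo}(C)$. We construct good patterns $\mathcal A_n$ and $\mathcal B_n$, each refining its predecessor, and isomorphisms $h_n:\mathcal A_n\to\mathcal B_n$ such that
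$$h_n(A)\cap C=f(A\cap C)\quad\text{for every box $A$ of }\mathcal A_n.\tag{3}$$
We also require that $h_{n+1}=h_n$ on the exterior of $\mathcal A_n$. Start with $\mathcal A_0=\mathcal B_0=\mathcal S_0$ and $h_0=\mathrm{id}$.

Suppose $n$ is even. Let $\mathcal A_{n+1}$ be some $\mathcal S_m$ that refines $\mathcal A_n$ and has mesh less than $1/(n+1)$. Transport it, with its bundle, by $h_n$. This gives a refinement of $\mathcal B_n$.

For each box $A$ of $\mathcal A_{n+1}$, assign the clopen set $f(A\cap C)$ to the box $h_n(A)$. By (3), these two sets lie in the same box of $\mathcal B_n$. So Lemma 5.1 applies and gives an isomorphism $g$ over $\mathcal B_n$. Put
$$h_{n+1}=gh_n,\qquad \mathcal B_{n+1}=h_{n+1}\mathcal A_{n+1}.$$
The required properties hold. When $n$ is odd, do the same with the two sides exchanged, using $f^{-1}$ and $h_n^{-1}$.

The meshes of both sequences tend to zero. For $m\ge n$, the maps $h_m$ and $h_n$ agree on the exterior of $\mathcal A_n$, and they send each box of $\mathcal A_n$ to the same box of $\mathcal B_n$. Hence both $h_n$ and $h_n^{-1}$ converge uniformly, to mutually inverse homeomorphisms of $N$.

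The limit of the $h_n$ fixes $\partial N$, and by (3) it restricts to $f$ on $C$. Extending it by the identity outside $N$ proves Theorem B. ∎
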